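\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A local limit theorem on the Manhattan lattice]{A local limit theorem for random walk on the randomly-oriented Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each horizontal and vertical line of $\Z^2$ is made one-way by an independent fair coin, and a random walker obeys these directions. We prove annealed and quenched local limit theorems for this walk on the scale $t^{2/3}$. In particular, the annealed return probability is asymptotic to a positive constant times $t^{-4/3}$. The quenched transition probabilities converge to a continuous, strictly positive kernel which is a function of two Brownian motions.
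\end{abstract}

\maketitle

\section{Introduction, notation and results}

Let $\omega_i(j)$, $i\in\{1,2\}$, $j\in\Z$, be independent uniform signs. Direct the horizontal line through $z=(z_1,z_2)\in\Z^2$ along $\omega_1(z_2)e_1$, and the vertical line along $\omega_2(z_1)e_2$. The walk $X_t$ crosses each of its two outgoing edges at rate one. We write $\mathbf P_x$, $\mathbf E_x$ for its law and expectation in a fixed environment, and $\P$, $\E$ for those of the environment. This paper is about the transition probabilities
\[
p_t(x,y):=\mathbf P_x(X_t=y).
\]

The model is due to Redner \cite{Red}, who predicted a limiting displacement profile on the scale $t^{2/3}$; see also \cite{BGKPR}. The local form of the prediction says that the return probability decays like $t^{-4/3}$. This is supported by simulations \cite{MNOV} and discussed in \cite[Section 1.4]{BP}.

Rigorous results have been far weaker. Ledger, T\'oth and Valk\'o \cite{LTV} placed the mean-square displacement $E(t)=\E\mathbf E_0|X_t|^2$ between $t^{5/4}$ and $t^{3/2}$ in the sense of Laplace transforms, and conjectured the order $t^{4/3}$. Bou-Rabee and Peres \cite{BP} recently proved transience, by showing that $\E p_t(0,0)$ is integrable.

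Our first theorem establishes the local form of the prediction.

\begin{thm}\label{thm:ann}
There is a bounded, continuous, strictly positive probability density $\varrho$ on $\R^2$ such that
\[
\lim_{t\to\infty}\ \sup_{z\in\Z^2}\big|t^{4/3}\,\E p_t(0,z)-\varrho(t^{-2/3}z)\big|=0 .
\]
In particular $\E p_t(0,0)\sim\varrho(0)\,t^{-4/3}$. All moments of $\varrho$ are finite, and they are the limits of the annealed moments of $t^{-2/3}X_t$.
\end{thm}

The last statement includes the conjecture of \cite{LTV} for the plane. Theorem \ref{thm:ann} is the average of a quenched statement. Let $W_i$ be the continuous function with $W_i(0)=0$ and slope $\omega_i(j)$ on $[j-\frac12,j+\frac12]$. Put
\[
B^T_i(\cdot):=T^{-1/3}W_i(T^{2/3}\,\cdot),\qquad
q^T_t(x,y):=T^{4/3}p_{Tt}\big(\lfloor T^{2/3}x\rfloor,\lfloor T^{2/3}y\rfloor\big).
\]
As $T\to\infty$, $B^T$ converges in law to a pair $B=(B_1,B_2)$ of independent two-sided Brownian motions.

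\begin{thm}\label{thm:que}
There is a measurable map $B\mapsto q^B$ with the following properties.
\begin{enumerate}[(i)]
\item Almost surely, $q^B_t(x,y)$ is continuous and strictly positive on $(0,\infty)\times\R^2\times\R^2$, and it is a Markov transition density preserving Lebesgue measure.
\item If the environments are coupled so that $B^T\to B$ locally uniformly in probability, then $q^T\to q^B$ locally uniformly in probability.
\end{enumerate}
Moreover, every moment of $t^{4/3}p_t(x,y)$ is bounded uniformly in $t,x,y$.
\end{thm}

The proof identifies $q^B$ as a vanishing-noise limit for the formal equation $\dot Z=(B_1'(Z_2),B_2'(Z_1))$; see Proposition \ref{prop:res}. That equation has no noise in time, yet given $B$ the position at any positive time has a density.

We know of no earlier local limit theorem for this walk. When only the horizontal lines are directed, the vertical coordinate is an autonomous random walk, and the return probability has order $t^{-5/4}$ \cite{CGPS}. The fully directed model is diffusive in dimensions $d\ge4$ \cite{KT}. For $d=3$, Nguyen \cite{Ngu} obtained the order $t\sqrt{\log t}$ of the mean-square displacement, in the Laplace sense and up to iterated logarithms. Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved power-law superdiffusion and regularity estimates for incompressible drifts whose stream matrix has a sufficiently small Hurst exponent. Here that exponent is $1/2$, and the argument below is not perturbative.

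\subsection*{Notation and plan of the proof}

Set $b(z,z\pm e_1)=\pm\omega_1(z_2)$ and $b(z,z\pm e_2)=\pm\omega_2(z_1)$. For a \emph{viscosity} $\nu\ge1$, consider the jump rates $\mathsf c=(\nu+b)/2$. The generator is $G=\nu S+A$, where
\[
Su(z)=\tfrac12\sum_{z'\sim z}(u(z')-u(z)),\qquad Au(z)=\tfrac12\sum_{z'\sim z}b(z,z')(u(z')-u(z)).
\]
The Manhattan walk is the case $\nu=1$. The adjoint $G^*=\nu S-A$ is obtained by reversing all lines, so each estimate for $G$ also holds for $G^*$. The \emph{stream function} is
\[
\Psi(z):=W_1(z_2)-W_2(z_1).
\]
The flow $b(z,z')$ equals $\Psi$ at the centre of the face to the left of $(z,z')$, minus $\Psi$ at the centre of the face to its right. The increment of $u$ along an edge $e$ is $\nabla_eu$, and the energy measure of $u$ is
\[
\mu_u(U):=\frac\nu2\sum_{z\in U\cap\Z^2}\ \sum_{i=1}^2|u(z+e_i)-u(z)|^2 .
\]

Throughout, $Q$ is a closed dyadic square of side $r$, and $aQ$ is its concentric dilation. Given $Q$, we write $Q_k(z)$ for the dyadic square of side $2^{-k}r$ containing $z$, with ties broken by the half-open convention. Sums over a length scale run over powers of two. Constants $c,C$ may change from line to line.

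The Dirichlet form of $G$ is that of simple random walk, so Nash's inequality alone gives only $p_t\le C/t$. Our basic estimate is a Poincar\'e inequality that sees the drift: a harmonic function with unit oscillation on $Q$ has energy at least of order $r^{1/2}$. Otherwise its level curves would follow those of $\Psi$, and these are too long and too crowded. The geometry is in Section \ref{s:geo} and the inequality in Section \ref{s:harm}.

Section \ref{s:heat} deduces bounds on the Green function and on the resolvent at complex frequencies. These make $q^T$ bounded and equicontinuous. Section \ref{s:visc} shows that there is only one limit point. The reason is that harmonic functions of $G$ and of $G^*$ have almost singular energy measures, which makes the resolvent insensitive to $\nu$. Section \ref{s:end} completes the proofs.

Several ideas are borrowed. Level curves of additive Brownian motion and of $\Psi$ were studied by Dalang and Mountford \cite{DM} and by Pete \cite{Pete}. Our lower bound on their length adapts the method of Aizenman and Burchard \cite{AB}, and the counting in Lemma \ref{lem:crowd} was suggested by \cite{ABP}. Planar transport equations are analysed through level curves in \cite{ABC}. We also use versions of Young's integral estimate \cite{You}, De Giorgi's counting of level sets, and Kakutani's affinity argument \cite{Kak}.

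\section{Level curves of the stream function}\label{s:geo}

In this section $\psi(z)=B_1(z_2)-B_2(z_1)$ with $B_1,B_2$ continuous. Whenever probabilities appear, $B_1,B_2$ are independent Brownian motions.

\subsection*{Rare events at many scales}

A \emph{rare family of order $a$} consists of events $F_j(Q)$, for $j\ge1$ and dyadic $Q$, such that $\P(F_j(Q))\le2^{-aj}$ and $F_j(Q)$ is determined by the increments of $\psi$ on $2^{-j}r\Z^2\cap11Q$. Given $Q$, the scale $i$ is \emph{spoiled} at $z$ if $F_j(Q_k(z))$ occurs for some $0\le k\le i<k+j$.

\begin{lem}\label{lem:rare}
For every $a'$ there is an $a$ with the following property. For each rare family of order $a$ there are events $F_N'(Q)$ of probability at most $2^{-a'N}$ such that, outside $\bigcup_{N\ge n}F'_N(Q)$, at most $n/10$ of the scales $0,\dots,n-1$ are spoiled at any $z\in3Q$. If the $F_j(Q)$ involve only $7Q$, then $F'$ is itself a rare family.
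\end{lem}

\begin{proof}
Let $F'_N(Q)$ be the event that, for some $z\in3Q$, there are disjoint intervals $[k_i,k_i+j_i)\subset[0,N)$ of total length at least $N/20$ for which all the events $F_{j_i}(Q_{k_i}(z))$ occur. The last assertion is then clear.

Suppose that more than $n/10$ of the first $n$ scales are spoiled at $z$. A minimal family of intervals $[k,k+j)$ responsible for them splits into two families of disjoint intervals. One of these covers more than $n/20$ points of $[0,n)$. Then $F_N'(Q)$ occurs, where $N$ is the larger of $n$ and the right endpoint of that family.

There are at most $C12^N$ choices of $Q_N(z)$ and of the intervals. Fix one, with $k_i$ increasing, and let $\xi_i$ be the vector of increments determining the $i$th event. A linear form in $\xi_i$ is the Wiener integral of a step function with steps of length $2^{-k_i-j_i}r$. For $l>i$, a linear form in $\xi_l$ has its integrand supported on a set of length $C2^{-k_l}r$. Their correlation is therefore at most
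\[
C2^{-(k_l-k_i-j_i)/2}\le C2^{-(l-i)/2}.
\]
So the covariance matrix of $(\xi_i)_i$ is at most $C_0$ times its block-diagonal part, with $C_0$ absolute. Under this condition, \cite[Theorem 1(i)]{CDP} states that $\E\prod f_i(\xi_i)\le\prod(\E f_i(\xi_i)^{C_0})^{1/C_0}$ for all $f_i\ge0$. Hence $\P(F'_N(Q))\le C12^N2^{-aN/(20C_0)}$.
\end{proof}

\subsection*{Regular squares}

Let $n$ be a power of two, let $h=(r/n)^{1/2}$, and consider the grid $(r/n)\Z^2\cap7Q$. We call $Q$ \emph{$n$-regular} if the following hold.
\begin{enumerate}
\item[(R1)] The values of $\psi$ at neighbouring grid points differ by at most $h\log n$.
\item[(R2)] In each row and each column, at most $n^{1/2}\log^4n$ grid points have $\psi$ in any one interval of length $h\log^2n$.
\item[(R3)] Every connected set of grid points in $5Q$ of diameter at least $r/2$ on which $\osc\psi\le h\log^2n$ has at least $n^{1+\beta}$ points.
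\end{enumerate}
If (R1) holds for all $n\ge m$, then chaining gives, in $7Q$,
\begin{equation}\label{eq:mod}
|\psi(z)-\psi(z')|\le Cs^{1/2}\log(r/s)\qquad\text{for }|z-z'|\le s\le r/m .
\end{equation}

\begin{lem}\label{lem:reg}
There is $\beta\in(0,1)$ such that $\P(Q\text{ is not $n$-regular})\le C_an^{-a}$ for every $a$.
\end{lem}

\begin{proof}
Gaussian tails handle (R1). From any starting point, a standard Gaussian walk of $7n$ steps makes on average at most $Cn^{1/2}\log^2n$ visits to an interval of length $2\log^2n$. By the Markov property it makes more than $n^{1/2}\log^4n$ visits with probability at most $Ce^{-c\log^2n}$. A union bound over the time of the first visit handles (R2). We treat (R3) in two steps.

\emph{Step 1.} We claim that there is $\beta_0\in(0,\frac12]$ with the following property. For $0<\eta<1$, outside an event of probability at most $C\eta$ determined by the increments in $11Q$, every curve from $Q$ to $\partial(3Q)$ on which $\osc\psi\le\eta r^{1/2}$ has length at least $c\eta^{-\beta_0}r$.

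Fix a large $j_0$. Call $Q$ \emph{flat} if $5Q$ contains a segment of length $r$ such that $\osc\psi\le2^{-j_0/4}r^{1/2}$ on the points of $2^{-j_0}r\Z^2$ within distance $2^{-j_0}r$ of it. Rounding $k+1$ equally spaced points of the segment to this grid gives one of at most $C_k2^{4j_0}$ tuples. Along such a tuple, one coordinate moves monotonically in steps of at least $r/(2k)$. Conditioning on the Brownian motion of the other coordinate, we get
\[
\P(Q\text{ is flat})\le C_k2^{4j_0-kj_0/4}.
\]
Let $F_j(Q)$ be empty for $j<j_0$, and the failure of (R1) at $n=2^j$ for $j\ge j_0$. Add flatness to $F_{j_0}(Q)$. If $j_0$ is large, Lemma \ref{lem:rare} applies with $a'=1$.

Take $r=1$ and $H=4^{j_0}$. It suffices to consider $\eta=H^{-K}$. With probability at least $1-C\eta$, at most a tenth of the first $2j_0K$ scales are spoiled at any $z\in3Q$. Each event spoils at least $j_0$ consecutive scales. So there are at least $K/2$ values $k<K$ for which no $F_j(Q_{2j_0k}(z))$ occurs.

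An \emph{arc of order $k$} is a piece of the curve, stopped when it first reaches distance $H^{-k}$ from its starting point. The curve begins with an arc of order $0$. Successive stopping cuts an arc of order $k$ into at least $H$ arcs of order $k+1$, its children, and a remainder.

Suppose that there are exactly $H$ children, and let $x,y$ be the endpoints of the arc. Every point $z$ of the arc has $|x-z|+|z-y|\le(H+3)H^{-k-1}$. Thus the arc and the segment $[x,y]$ are within Hausdorff distance $2^{1-j_0}H^{-k}$. By \eqref{eq:mod}, either $Q_{2j_0k}(z)$ is flat or it violates (R1) for some $n\ge2^{j_0}$.

Along every line of descent, therefore, at least $K/2$ arcs have $H+1$ or more children. If a unit mass is split equally among children, each arc of order $K$ receives at most $(H(H+1))^{-K/2}$. So the length of the curve is at least $(1+1/H)^{K/2}$, which proves the claim.

\emph{Step 2.} Take $r=1$ and assume \eqref{eq:mod} with $m=n$. A set as in (R3) contains a self-avoiding grid path of diameter at least $1/2$, and $\osc\psi\le n^{-1/3}$ on the corresponding polygonal curve. Let $n'\asymp n^{\beta_0/8}$ be a power of two. Call a dyadic square of side $1/n'$ in $7Q$ \emph{faulty} if the exceptional event of Step 1 occurs for it with $\eta=n^{-1/4}$. If the curve meets a square that is not faulty, its length is at least $cn^{\beta_0/8}$. This gives (R3) with $\beta=\beta_0/10$.

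Fix $k$. The probability of finding $k$ faulty squares whose $11$-fold dilations have disjoint projections on both axes is at most $(Cn'^2n^{-1/4})^k\le C^kn^{-k/8}$. If there are no such squares, all faulty squares lie in $k$ horizontal and $k$ vertical strips of width $C/n'$.

A curve of diameter $1/2$ in the union of these strips has a point at distance $c_k$ from all their crossings. Near that point it travels a distance $c_k/2$ in a strip of width $C_k/n'$. One of $B_1,B_2$ then oscillates by at most $n'^{-1/3}$ on an interval of length $c_k/4$, unless (R1) fails at some ratio larger than $n'$. Both events have probability smaller than any power of $n$, the first by the small-ball estimate for Brownian motion. Since $k$ is arbitrary, the lemma follows.
\end{proof}

\subsection*{Tame squares}

Fix
\[
J=\lceil150/\beta\rceil,\qquad\kappa=300J,\qquad\theta=\beta/(100\kappa),
\]
and then a large absolute constant $m_0$. For $m\ge m_0$, say that $\psi$ is \emph{$m$-tame on $Q$} if every dyadic $Q'$ with $7Q'\subset7Q$, of side $s$, is $n$-regular for all $n\ge m(r/s)^\theta$.

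In the lattice environment, a square $Q$ with $r\ge1$ is \emph{$m$-tame} if $|\Psi-\psi|\le mr^\theta$ on $7Q$ for some $\psi$ that is $m$-tame on $Q$. Let $M(Q)$ be the least such integer $m$. If $Q$ is $m$-tame, then each $Q'$ as above with $s\ge1$ is $m(r/s)^\theta$-tame. Also, by \eqref{eq:mod}, in $7Q$ we have
\begin{equation}\label{eq:varpi}
|\Psi(z)-\Psi(z')|\le\varpi(s):=Cm\,r^{1/2}(s/r)^{9/20}\qquad\text{for }|z-z'|\le s,\quad 1\le s\le r .
\end{equation}

Call $Q$ \emph{good} if it is $m_1$-tame, with $m_1$ as in the next lemma. Call it \emph{$k$-excellent} if it is good and, for all $n\le k$ and $z\in3Q$, at least $9n/10$ of the squares $Q_0(z),\dots,Q_{n-1}(z)$ are good.

\begin{lem}\label{lem:tame}
Every moment of $M(Q)$ is bounded uniformly in $Q$. Further, there is $m_1$ such that the following holds for every $k$ and every $n$ with $2^n\le r^{1/2}$. With probability at least $1-C_k2^{-100n}$, for all $z\in3Q$ at least $9n/10$ of the squares $Q_0(z),\dots,Q_{n-1}(z)$ are $k$-excellent.
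\end{lem}

\begin{proof}
By \cite{KMT} we can couple $\Psi$ with a Brownian $\psi$, shifted by a constant, so that
\[
\P\Big(\max_{20Q}|\Psi-\psi|>C\log r+x\Big)\le Ce^{-cx}.
\]
Let $F_j(Q)$ be the event that some $Q'$ of side $2^{-i}r$ with $7Q'\subset7Q$ is not $n$-regular, where $n=2^{j-i}\ge m2^{i\theta}$. Here $n\ge m$ and $n^{1+1/\theta}\ge2^j$. So Lemma \ref{lem:reg} gives $\P(F_j(Q))\le C_am^{-a}2^{-aj}$ for every $a$, and the first statement follows.

For $m=m_1$ large, apply Lemma \ref{lem:rare} to $F$, and then to $F\cup F'$ with $a'=100$. We may assume that $r$ is large in terms of $k$ and that $|\Psi-\psi|\le r^{\theta/4}$ on $20Q$. Then $Q_i(z)$ is $k$-excellent at every scale $i<n$ that $F\cup F'$ does not spoil.
\end{proof}

The final lemma of this section says that approximate level curves must crowd together. It is essential that the exponent exceeds $1/2$.

\begin{lem}\label{lem:crowd}
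Let $\psi$ be $m$-tame on $Q$, let $n\ge m^2$ be a power of four, and put $\delta=n^{-J}$. Take $N\ge1/\delta$ disjoint simple arcs or loops in $3Q$, each of diameter at least $r/(2n)$, on each of which $\osc\psi\le(\delta r)^{1/2}$. If $N(Q')$ is the number of them that meet $Q'$, then
\[
\sum_{Q'\text{ dyadic of side }\delta r}N(Q')^2\ge N^2\delta^{-1/2-\beta/4}.
\]
\end{lem}

\begin{proof}
Take $r=1$. After possibly exchanging the axes, a proportion $cn^{-2}$ of the curves cross the same strip $I\times\R$, where $I$ is a dyadic interval of length $n^{-2}$. Keep one crossing arc of each, and number these arcs $\gamma_i$ from bottom to top. The arcs that meet any given square have consecutive indices.

Let $I_i$ be the projection of $\gamma_i$ on the vertical axis, and put $g_i=\max_{I_i}B_1-\max_IB_2$. Then $|\psi-g_i|\le\delta^{1/2}$ on $\gamma_i$. By (R2) at ratio $n^6$ we have $\osc_IB_2\ge2n^{-3}$. Hence $\osc_{I_i}B_1\ge n^{-3}$, and \eqref{eq:mod} gives $|I_i|\ge n^{-7}$.

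Keep a proportion $cn^{-7}$ of the arcs for which the $I_i$ share a point. Both endpoints of $I_i$ are nondecreasing in $i$. Splitting $I_i$ at the shared point shows that $g_i$ is the maximum of two monotone sequences, so its total variation is at most $n$. Next keep a proportion $cn^{-3}$ of the arcs that start in the same dyadic square of side $n^{-3}$. Cut them into $n^3$ consecutive groups, and choose a group on which $g$ has variation at most $n^{-2}$. Put $l=4n^{1/2}$. After trimming we have $N_0\ge Nn^{-16}$ arcs, with $N_0$ divisible by $l^{J-3}$.

Call a block of consecutive arcs \emph{rich at stage $k$} if $g$ has variation at most $n^{-(k+1)/2}$ on it, and at least $n^{(1+\beta/2)(k-3)}$ dyadic squares of side $n^{-k}$ meet all of its arcs. Our $N_0$ arcs form a rich block at stage $3$. Cut a block that is rich at stage $k<J$ into $l$ equal sub-blocks. We claim that at least half of them are rich at stage $k+1$.

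The condition on $g$ fails for at most a quarter of the sub-blocks. From the squares that meet all arcs of the block, select a family $\mathcal F$, of proportion at least $c$, with disjoint sevenfold dilations. Each $Q'\in\mathcal F$ is $n$-regular, since $mn^{k\theta}\le n$. Consider the dyadic squares of side $n^{-k-1}$ that meet $3Q'$ and some arc of the block. By \eqref{eq:mod}, the values of $\psi$ at their corners lie in one interval of length $n^{-(k+1)/2}\log^2n$. So by (R2) there are at most $Cn^{3/2}\log^4n$ of these small squares, and by (R3) each arc meets at least $n^{1+\beta}$ of them.

A small square meets some but not all arcs of a sub-block for at most two sub-blocks. Hence, for three quarters of the sub-blocks, the number of small squares that meet all their arcs is at least
\[
|\mathcal F|\big(n^{1+\beta}-Cn^{3/2}l^{-1}\log^4n\big)\ge\tfrac12|\mathcal F|\,n^{1+\beta}.
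\]
This proves the claim.

At stage $J$ there are at least $(l/2)^{J-3}$ disjoint rich blocks, each of size $N_0l^{3-J}$. Therefore
\[
\sum N(Q')^2\ge N_0^2(2l)^{3-J}n^{(1+\beta/2)(J-3)}\ge N^2n^{-36}\delta^{-1/2-\beta/2},
\]
and $n^{-36}\ge\delta^{\beta/4}$ by the choice of $J$.
\end{proof}

\section{Proof of the Poincar\'e and Harnack inequalities}\label{s:harm}

This section is deterministic. The square $Q$ is $m$-tame and $\nu\ge1$ is arbitrary. We call $u$ \emph{harmonic} in a square if $Gu=0$ at its interior sites. The walk can leave every finite set, so the maximum principle holds: each interior site $z$ is joined to the boundary by a lattice path on which $u\ge u(z)$, and by one on which $u\le u(z)$. When we speak of level curves, lattice functions are extended affinely to the two triangles of each face.

Write $[u(z),u(z')]$ for the interval between the two values. Taylor's formula gives
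\begin{equation}\label{eq:chain}
Gf(u)(z)=f'(u(z))\,Gu(z)+\sum_{z'\sim z}\mathsf c(z,z')\int_{[u(z),u(z')]}f''(t)\,|u(z')-t|\,dt .
\end{equation}
For an interval $I$, let $u_I$ be $u$ truncated to $I$, and define
\[
\cE_I(u;U):=\sum_{z\sim z'\text{ in }U}\mathsf c(z,z')\int_{I\cap[u(z),u(z')]}|u(z')-t|\,dt ,
\]
where the sum is over ordered pairs. Then $\frac\nu2\sum_{e\subset U}(\nabla_eu_I)^2\le\cE_I(u;U)\le\mu_u(U)$.

\begin{lem}[Summation by parts]\label{lem:young}
Let $1\le d\le r/4$ be dyadic. If $H$ is supported in $6Q$, then
\begin{equation}\label{eq:young}
\Big|\sum_z\omega_1(z_2)H(z)\Big|\le\frac{\varpi(d)}d\|H\|_{\ell^1}+\sum_{1\le s<d}\frac{\varpi(s)}s\|H(\cdot+se_2)-H\|_{\ell^1},
\end{equation}
and likewise for $\omega_2$. Suppose that $|\nabla^j\varphi|\le Cd^{-j}$ for $j=1,2$, and that $V\subset5Q$ contains all edges on which $\varphi$ varies. Then for every $F$,
\begin{equation}\label{eq:test}
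\Big|\sum FG^*\varphi\Big|\le C\,\frac{\nu+\varpi(d)}{d^2}\sum_{\dist(z,V)\le d}|F(z)|+\frac Cd\sum_{1\le s<d}\frac{\varpi(s)}s\max_{|h|\le s}\sum_{z\in V}|F(z+h)-F(z)| .
\end{equation}
\end{lem}

\begin{proof}
Let $\omega^{(s)}(y)=s^{-1}\sum_{0\le j<s}\omega_1(y+j)$. By \eqref{eq:varpi}, $|\omega^{(s)}|\le\varpi(s)/s$. Also
\[
\omega_1(y)=\omega^{(d)}(y)+\tfrac12\sum_{1\le s<d}\big(\omega^{(s)}(y)-\omega^{(s)}(y+s)\big),
\]
which gives \eqref{eq:young}. For \eqref{eq:test}, take $H$ to be $F$ times a central difference of $\varphi$.
\end{proof}

\subsection*{The flow must cross level curves}

Let $n\ge m^2$ be a power of four, $\delta=n^{-J}$ and $N=\delta^{-40}$, and suppose that $r\ge N$. For an \emph{offset} $a\in\{\frac12,\frac32,\dots,\delta^2r-\frac12\}$, the \emph{net} is the union of the lines $z_i\in a+\delta^2r\Z$, $i=1,2$. Fix a smooth nondecreasing function $f_0$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$.

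\begin{lem}\label{lem:flux}
Let $U\subset3Q$ be a square with corners in $\delta r\Z^2$, and let $w$ be a lattice function. Suppose that $U$ contains connected sets $K_0,K_1$ of diameter at least $r/n$, with $w\le0$ on $K_0$ and $w\ge1$ on $K_1$. Suppose also that
\begin{equation}\label{eq:hyp}
\sum_{Q'\subset U\text{ dyadic of side }s}(\osc_{Q'}w_{[0,1]})^2\le(r/s)^{1/2+\beta/8},\qquad1\le s\le\delta r .
\end{equation}
Then for at least half of the offsets there are $t\in[\frac14,\frac34]$ and a Jordan curve $\Gamma\subset U\setminus\Z^2$ with the following properties. The curve lies in the union of the net, $\{w=t\}$ and $\{w=t+\frac1{4N}\}$. If $D$ is the set of sites inside $\Gamma$ and $F=f_0(4N(w-t))$, then
\begin{equation}\label{eq:flux}
\Big|\sum_{z\in D}AF(z)\Big|+\sum_{e:\,e\cap\Gamma\neq\emptyset}|\nabla_eF|\ge\delta r^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Choose levels $t_i=t_0+i/(4N)\in[\frac14,\frac34]$, $0\le i\le N$, different from the values of $w$ at sites and at midpoints of edges. Put $F_i=f_0(4N(w-t_i))$. These level sets consist of disjoint simple loops and arcs ending on $\partial U$, and the regions between them form a tree. On the path of this tree from $K_0$ to $K_1$, let $\gamma_i$ be the first curve of level $t_i$. The curves $\gamma_i$ separate $K_0$ from $K_1$ in this order, and each has diameter at least $r/(2n)$.

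Define
\[
Y_i=\sum_{1\le s\le\delta^{32}r}\varpi(s)\sum_{Q'}\osc_{Q'}F_i ,
\]
where $Q'$ runs over the dyadic squares of side $s$ in $U$ that the net crosses. A given square is crossed for a proportion at most $2s/(\delta^2r)$ of the offsets. Moreover $\sum_i\osc_{Q'}F_i\le CN\osc_{Q'}w_{[0,1]}$. By \eqref{eq:hyp} and Cauchy--Schwarz, the average of $Y_i$ over $i$ and the offset is at most
\[
Cm\,r^{1/2}\delta^{-2}\sum_{s\le\delta^{32}r}(s/r)^{9/20-1/4-\beta/16}\le Cm\,\delta^2r^{1/2}.
\]
So for at least half of the offsets, $Y_i\le\delta r^{1/2}$ for all but $N/4$ indices $i<N$. Fix such an offset and discard the exceptional indices.

The net cuts $U$ into cells. Discard $i$ if some cell meets $\gamma_i$ but not $\gamma_{i+1}$. Each cell does this for at most one $i$, so at most $C\delta^{-4}$ indices are lost. For a remaining $i$, the boundary of any cell that meets $\gamma_i$ contains a \emph{crosscut}: an arc of the net joining $\gamma_i$ to $\gamma_{i+1}$ through the region between them. These regions are disjoint, and the net has length at most $C\delta^{-2}r$ in $U$. After discarding $C\delta^{-34}$ more indices, all crosscuts have length at most $\delta^{32}r$. At least $N/2$ indices remain.

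Fix one of them, and two disjoint cells meeting $\gamma_i$. A crosscut from each cell, together with arcs of $\gamma_i$ and $\gamma_{i+1}$, forms a Jordan curve $\Gamma$. Since $b$ is divergence-free, $AF_i$ is the divergence of $b(z,z')\frac12(F_i(z)+F_i(z'))$. Thus $\sum_DAF_i$ is a sum over the successive crossings of edges by $\Gamma$. Each term is the mean of $F_i$ at the ends of the edge, multiplied by the increment of $\Psi$ between the centres of the faces before and after the crossing.

At an edge $e$ crossed by $\gamma_i$, the mean is $0$ up to an error of at most $|\nabla_eF_i|$. On $\gamma_{i+1}$ it is $1$ up to the same error, and there the increments of $\Psi$ telescope. By \eqref{eq:young} with $d=\delta^{32}r$, applied to each straight piece, a crosscut contributes at most $C\varpi(\delta^{32}r)+CY_i$. So if \eqref{eq:flux} fails, the values of $\Psi$ in the two cells differ by at most $C\delta r^{1/2}+C\varpi(\delta^2r)$.

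If \eqref{eq:flux} failed for all these Jordan curves, we would have $\osc_{\gamma_i}\psi\le(\delta r)^{1/2}$ for at least $N/2$ indices. A square $Q'\subset U$ meets at most $4N\osc_{Q'}w_{[0,1]}+1$ of the $\gamma_i$. Lemma \ref{lem:crowd} and \eqref{eq:hyp} would then give
\[
\tfrac14N^2\delta^{-1/2-\beta/4}\le CN^2\delta^{-1/2-\beta/8}+C\delta^{-2},
\]
which is false when $m_0$ is large.
\end{proof}

\begin{prop}[Poincar\'e inequality]\label{prop:poin}
If $u$ is harmonic in $3Q$, then for every interval $I$,
\[
r^{1/2}(\osc_Qu_I)^2\le m^\kappa\,\cE_I(u;3Q).
\]
\end{prop}

We will often sum this over dyadic squares $Q'\subset5Q$ of a side $s\le r/4$. If $u$ is harmonic in each $3Q'$ and these lie in a set $V$, the result is
\begin{equation}\label{eq:besov}
\sum_{Q'}(\osc_{Q'}u_I)^2\le Cm^\kappa(r/s)^{1/2+\beta/100}\,r^{-1/2}\cE_I(u;V).
\end{equation}
By Cauchy--Schwarz, for $|h|\le s$ it follows that
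\begin{equation}\label{eq:shift}
\sum_z|u_I(z+h)-u_I(z)|\le Cr^2(s/r)^{2/3}\big(m^\kappa r^{-1/2}\cE_I(u;V)\big)^{1/2},
\end{equation}
where $z$ ranges over the sites whose $s$-neighbourhood is covered by the $Q'$.

\begin{proof}[Proof of Proposition \ref{prop:poin}]
Shrinking $I$ and rescaling $u$, we may assume that $I=[0,1]$, $\min_Qu\le0$ and $\max_Qu\ge1$. Write $\cE=\cE_I(u;3Q)$. The maximum principle gives paths from $Q$ to $\partial(3Q)$ on which $u\le0$ and $u\ge1$, respectively. Hence $\sum(\nabla_eu_I)^2\ge c/r$ along the boundary of each concentric lattice square between $Q$ and $3Q$, and so $\cE\ge c\nu$.

Let $n$ be the least power of four with $n\ge m^2$, so that $m^{-\kappa}\le\delta^{100}$. The bound $\cE\ge c\nu$ settles the cases $r<N$ and $\nu>r^{1/2}$.

For the other cases we use induction on $r$, for all $m\ge m_0$ at once. Suppose that $\cE<m^{-\kappa}r^{1/2}$. By the induction hypothesis, \eqref{eq:besov} holds for $s\le\delta r$. It gives \eqref{eq:hyp} for $w=u$ and $U=2Q$, so Lemma \ref{lem:flux} applies.

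The average over offsets of $\nu\sum_{e\text{ meets the net}}|\nabla_eu_I|$, with $e\subset U$, is at most $C\delta^{-2}(\nu\cE)^{1/2}$. Choose an offset from the lemma for which this sum is at most four times its average. By \eqref{eq:chain}, $|\sum_DGF|\le CN^2\cE$. Also $|\sum_DSF|\le\sum_{e\cap\Gamma\ne\emptyset}|\nabla_eF|$. On every edge $|\nabla_eF|\le CN|\nabla_eu_I|$. On an edge that meets one of the two level sets we have $|\nabla_eF|\le CN^2(\nabla_eu_I)^2$, because $f_0'(0)=f_0'(1)=0$. So the left side of \eqref{eq:flux} is at most
\[
CN^2\cE+CN\delta^{-2}(\nu\cE)^{1/2}\le C\delta^8r^{1/2},
\]
a contradiction.
\end{proof}

\begin{prop}[Harnack inequality]\label{prop:har}
For all $m$ and $\eta>0$ there is $C$ such that the following holds when $r\ge\max(\nu^2,C)$. Let $U\subset U'\subset5Q$ be squares with $\dist(U,\partial U')\ge\eta r$, and let $u\ge0$ be harmonic in $U'$. Then
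\[
\cE_{[0,t]}(u;U)\le Ct^2r^{1/2}\quad\text{for all }t>0,\qquad\text{and}\qquad\max_Uu\le C\min_Uu .
\]
\end{prop}

\begin{proof}
For the first bound take $t=1$ and $F=\frac12(1-u)_+^2$. Let $U=V_1\subset V_2\subset\cdots$ be squares inside $U'$ with gaps comparable to $\eta2^{-j}r$, stopping when the gap reaches a large constant. Put $x_j=1+r^{-1/2}\cE_{[0,1]}(u;V_j)$.

Let $\varphi\ge0$ be a cutoff equal to $1$ on $V_j$ that drops to $0$ in the middle of the $j$th gap. By \eqref{eq:chain}, $\cE_{[0,1]}(u;V_j)\le\sum\varphi GF=\sum FG^*\varphi$. Now \eqref{eq:test} and \eqref{eq:shift} give $x_j\le C4^jx_{j+1}^{1/2}$. At the last index, $2^j\ge cr$, and $x_j\le Cr^2$ because $GF\le\nu$. Iterating gives $x_1\le C$.

Suppose next that $\min_Uu\le t$ and $\max_Uu\ge2t$. Fix squares $U_1\subset U_2$ evenly spaced between $U$ and $U'$. By the maximum principle, every circuit in $U_1$ around $U$ contains a point where $u=3t/2$. So at least $cr/s$ dyadic squares of side $s$ in $U_1$ contain such a point. By the first bound on $U_2$ and \eqref{eq:besov}, at most $C(r/s)^{2/3}$ of them have $\osc u_{[0,2t]}\ge t/2$.

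Taking $s$ to be a small fixed multiple of $r$, we find a square of side $s$ on which $t<u<2t$. Different values $t\in2^\Z$ give different squares. Hence there are at most $C$ such values, which proves the second bound.
\end{proof}

In particular, if $Q_k(z)$ is good, its side is at least $\max(\nu^2,C)$, and $u$ is harmonic in $3Q_k(z)$, then
\begin{equation}\label{eq:decay}
\osc_{3Q_{k+1}(z)}u\le(1-c)\osc_{3Q_k(z)}u .
\end{equation}

\section{Proof of the heat kernel bounds}\label{s:heat}

In this section $\nu=1$. The square $Q$ is $m$-tame, and $K$ denotes a quantity bounded by $m^C$.

\subsection*{The Green function}

Let $g(x,y)$ be the expected time spent at $y$ by the walk started from $x$, before it reaches $\partial(7Q)$.

\begin{lem}\label{lem:green}
\begin{enumerate}[(i)]
\item There is a number $g_0$ such that, for $x,y\in5Q$,
\[
|g(x,y)-g_0|\le Cm^\kappa r^{-1/2}\Big(\frac r{1+|x-y|}\Big)^{2/3}.
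\]
\item For every function $u$ there is $w$ such that $u+w$ is harmonic in $3Q$ and $\max_{3Q}|w|^2\le Cm^{2\kappa}r\sum_{3Q}|Gu|^2$. Moreover,
\begin{equation}\label{eq:morrey}
(\osc_Qu)^2\le Cm^{2\kappa}\Big(r^{-1/2}\mu_u(3Q)+r\sum_{3Q}|Gu|^2\Big).
\end{equation}
\item If $r\ge C$ and $x\in Q$, then $\sum_{y\in4Q\setminus2Q}g(x,y)\ge r^{3/2}/K$.
\item If $r\ge C$ and $Q$ is good, then $g(x,y)\ge cr^{-1/2}$ for $x,y\in Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $u=g(\cdot,y)$, extended by zero. For an interval $I\subset[0,\infty)$, sum \eqref{eq:chain} over $\Z^2$ with $f''=\mathbf 1_I$ and $f(0)=f'(0)=0$. This gives
\begin{equation}\label{eq:unit}
\cE_I(u;\Z^2)=f'(u(y))\le|I| .
\end{equation}
Taking $I$ to be the range of $u$ on an edge gives $|\nabla_eu|\le2$. Now take $I$ to be its range on a dyadic square $Q'\subset5Q$ of side $s\le r/4$ with $y\notin3Q'$. Proposition \ref{prop:poin} gives
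\[
\osc_{Q'}u\le m^\kappa r^{-1/2}(r/s)^{2/3}.
\]
We can move $x$ to any point of $5Q$ at distance at least $r$ from $y$ through a chain of such squares, and of boundedly many edges. The chain uses boundedly many squares of each side $s\ge c|x-y|$. The same argument applies in the variable $y$, with $G^*$. Any two pairs of points at distance at least $r$ are connected by boundedly many such moves, so (i) follows.

(ii) Let $f=Gu$ on $3Q$. Extend $f$ by a constant on $5Q\setminus3Q$, and by zero outside, so that $\sum f=0$. Put $w=\sum_yg(\cdot,y)f(y)$. The number $g_0$ drops out, and (i) with Cauchy--Schwarz gives $\max_{5Q}|w|\le Cm^\kappa r^{1/2}\|f\|_{\ell^2}$. Consequently
\[
\mu_w(\Z^2)=\sum wf\le Cm^\kappa r^{3/2}\|f\|_{\ell^2}^2 .
\]
Now apply Proposition \ref{prop:poin} to $u+w$.

(iii) Let $v=g(x,\cdot)$ and $\Theta=r^{-3/2}\sum_{4Q\setminus2Q}v$. By (i) and \eqref{eq:unit}, the energy of $v$ in this annulus is at most $Kr^{-1/2}$. Let $\varphi$ drop from $1$ to $0$ in the middle of the annulus, so that $\sum vG\varphi=-1$. By \eqref{eq:test} and \eqref{eq:shift},
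\[
1\le K\Theta+K\sum_{\sigma\le1}\sigma^{-11/20}\min(\Theta,\sigma^{2/3})\le K(\Theta+\Theta^{1/8}).
\]

(iv) By (iii), $v\ge cr^{-1/2}$ somewhere in the annulus. A bounded number of applications of Proposition \ref{prop:har} extends this to $\partial(3Q)$. Since $G^*v\le0$, the bound also holds inside.
\end{proof}

\subsection*{Regularity in time}

There is no spectral theorem for $G$, so we must rule out solutions that oscillate quickly in time and lose little energy. The next lemma does this. It uses the fact that the exponent $3/2$ relating time to space is larger than $1$. Put
\[
\cG=r^{3/2}G,\qquad\|u\|_U=r^{-1}\|u\|_{\ell^2(U)},\qquad[u]_U=r^{-1/4}\mu_u(U)^{1/2}+|\zeta|^{1/3}\|u\|_U .
\]

\begin{lem}\label{lem:sub}
Let $r\ge C$, and let $U\subset U'\subset5Q$ be squares with $\dist(U,\partial U')\ge r/1000$. If $\operatorname{Re}\zeta=1$ and $\zeta u-\cG u=f$, then
\[
[u]_U\le K|\zeta|^{-1/32}\big([u]_{U'}+[f]_{U'}\big).
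\]
\end{lem}

\begin{proof}
We may assume that $Z=|\zeta|$ is large and that $[u]_{U'}+[f]_{U'}=1$. Then $\|u\|_{U'},\|f\|_{U'}\le Z^{-1/3}$ and $\|\cG u\|_{U'}\le2Z^{2/3}$. Let $V$ be the square halfway between $U$ and $U'$. For $\sigma\le c$ put
\[
\Omega(\sigma)=\max_{|h|\le\sigma r}\|u(\cdot+h)-u\|_V .
\]
Summing \eqref{eq:morrey} over squares of side comparable to $\sigma r$ gives
\[
\Omega(\sigma)\le K\sigma^{-1/100}\big(\sigma^{3/4}+\sigma^{3/2}Z^{2/3}\big),
\]
and the same bound holds on a somewhat larger square. We use it for $\sigma\le\sigma_0=Z^{-8/9}$, where the first term dominates. A longer translation is a composition of $C\sigma/\sigma_0$ short ones. Therefore
\begin{equation}\label{eq:Omega}
\Omega(\sigma)\le K\big(\sigma^{2/3}+\sigma Z^{1/4}\big).
\end{equation}
If $\sigma_0r<1$, we use unit steps instead. They give $\Omega(\sigma)\le C\sigma r^{1/4}$, so \eqref{eq:Omega} still holds.

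To bound the energy, use the identity
\[
G|u|^2=2\operatorname{Re}(\bar uGu)+\sum_{z'}\mathsf c(\cdot,z')|u(z')-u|^2
\]
and the inequality $\operatorname{Re}(\bar u\,\cG u)\ge-|u||f|$. Sum against a cutoff that equals $1$ near $U$ and is supported in $V$, and apply \eqref{eq:test} to $F=|u|^2$. This yields
\[
r^{-1/2}\mu_u(U)\le K\|u\|_{U'}\Big(\|f\|_{U'}+\|u\|_{U'}+\sum_{\sigma\le c}\sigma^{-11/20}\Omega(\sigma)\Big)\le KZ^{-1/12}.
\]

To bound $\|u\|_U$, put $\eta=Z^{-5/8}$. If $\eta r<1$, then $\|\cG u\|_U\le4r^{3/2}\|u\|_{U'}\le4Z^{15/16-1/3}$, and the equation gives the required bound.

Otherwise let $\chi$ be a probability kernel supported in the ball of radius $\eta r$, with $|\nabla^j\chi|\le C(\eta r)^{-2-j}$ for $j\le2$. Apply \eqref{eq:test} with $F=u$ to the translates of $\chi$, and take the $\ell^2$ norm over their centres. We obtain
\begin{align*}
\|\chi*\cG u\|_U&\le K\eta^{-31/20}\|u\|_{U'}+K\eta^{-1}\sum_{\sigma\le\eta}\sigma^{-11/20}\Omega(\sigma)\\
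&\le K\big(Z^{31/32-1/3}+Z^{5/8}+Z^{19/32}\big).
\end{align*}
Now $\zeta\,\chi*u=\chi*f+\chi*\cG u$, and $\|u-\chi*u\|_U\le\Omega(\eta)\le KZ^{-3/8}$. Hence $\|u\|_U\le KZ^{-1/3-1/32}$.
\end{proof}

\begin{prop}\label{prop:heat}
There is $\alpha>0$ with the following property. Let $Q,\widetilde Q$ be dyadic squares of side $r\ge C$, and let $x\in Q$, $y\in\widetilde Q$ and $t\in[r^{3/2},3r^{3/2}]$ vary. Then
\begin{gather}
p_t(x,y)+t|\partial_tp_t(x,y)|\le M(Q)^CM(\widetilde Q)^C\,r^{-2},\label{eq:upper}\\
\E\sup_{t,x,y}\ \max_{|x'-x|\le2^{-n}r}|p_t(x',y)-p_t(x,y)|\le C2^{-\alpha n}r^{-2}\qquad\text{if }2^n\le r^{1/2},\label{eq:holder}\\
\E\max_x\mathbf P_x\Big(\sup_{s\le3r^{3/2}}|X_s-x|>\xi r\Big)\le C_a\xi^{-a}\qquad\text{for all }a,\xi\ge1.\label{eq:tail}
\end{gather}
The same bounds hold for the reversed walk, whose kernel is $p_t(y,x)$.
\end{prop}

\begin{proof}
Take $m=M(Q)$. Let $\|f\|_{\Z^2}=1$, $\operatorname{Re}\zeta=1$ and $u_j=(\zeta-\cG)^{-j}f$. The energy identity gives $[u_j]_{\Z^2}\le2|\zeta|^{1/3}$ for $j\ge1$. Apply Lemma \ref{lem:sub} successively on $150$ nested squares between $5Q$ and $3Q$. This gives $[u_j]_{3Q}\le K|\zeta|^{-4}$ for $j\ge151$. Since $\cG u_{152}=\zeta u_{152}-u_{151}$, inequality \eqref{eq:morrey} gives $\max_Q|u_{152}|\le K|\zeta|^{-3}$. By Laplace inversion,
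\[
e^{s\cG}f=\frac{151!}{2\pi s^{151}}\int_\R e^{\zeta s}\,u_{152}\ d\operatorname{Im}\zeta .
\]
So $e^{s\cG}f(x)$ and its derivative in $s$ are bounded by $K$ for $\frac12\le s\le3$. By duality, $p_{t/2}(x,\cdot)$ and $t\partial_tp_{t/2}(x,\cdot)$ have $\ell^2$ norm at most $M(Q)^C/r$. The same holds for $p_{t/2}(\cdot,y)$ with $M(\widetilde Q)$. The Chapman--Kolmogorov equation now gives \eqref{eq:upper}.

For \eqref{eq:holder} let $u=p_t(\cdot,y)$, so that $Gu=\partial_tu$. By \eqref{eq:upper} and Lemma \ref{lem:tame}, $|u|+r^{3/2}|Gu|\le\Lambda r^{-2}$ on $5Q$. Here $\Lambda$ denotes a variable that does not depend on $t,x,y$ and has all moments bounded. Apply Lemma \ref{lem:green}(ii) on $Q'=Q_{\lfloor n/2\rfloor}(x)$. In $3Q'$, the function $u$ differs from a harmonic function by at most $\Lambda r^{-2}2^{-n/2}$.

On the event of Lemma \ref{lem:tame}, at least $2n/5$ of the squares $Q_k(x)$ with $\lfloor n/2\rfloor\le k<n$ are good. Then \eqref{eq:decay} gives $\osc_{3Q_n(x)}u\le\Lambda r^{-2}2^{-\alpha n}$. Cauchy--Schwarz handles the complementary event.

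For \eqref{eq:tail}, let $\mathcal T$ be the time spent in $4Q\setminus2Q$ before reaching $\partial(7Q)$. Parts (i) and (iii) of Lemma \ref{lem:green} give
\[
\mathbf E_x\mathcal T\ge r^{3/2}/K,\qquad\max_{x'\in4Q}\mathbf E_{x'}\mathcal T\le K\,\mathbf E_x\mathcal T .
\]
By the Markov property, $\mathbf E_x\mathcal T^2\le K(\mathbf E_x\mathcal T)^2$. The Paley--Zygmund inequality then gives $\mathbf E_xe^{-\mathcal T/r^{3/2}}\le1-1/K$.

Let $M$ be the largest $M(Q')$ among the dyadic squares of side $r$ within distance $\xi r$ of $Q$. To travel the distance $\xi r$, the walk must make at least $\lfloor\xi/10\rfloor$ successive exits of this kind. So the probability in \eqref{eq:tail} is at most $e^3(1-M^{-C})^{\lfloor\xi/10\rfloor}$. Finally $\E M^a\le C_a\xi^2$ for every $a$, which proves \eqref{eq:tail}.
\end{proof}

\section{Proof of the convergence of resolvents}\label{s:visc}

\subsection*{Singularity of the energy measures}

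Again let $\nu\ge1$ be arbitrary. For two functions $u,v$, write $\cH(P)=(\mu_u(P)\mu_v(P))^{1/2}$. By Cauchy--Schwarz, the sum of $\cH$ over a partition can only decrease when the partition is refined. A \emph{box} is a half-open square with integer corners.

\begin{lem}\label{lem:step}
There are $j\ge2$, $c>0$ and $R_0$ such that the following holds. Let $Q$ be $j$-excellent with $r\ge R_0\nu^2$, and let $P\subset3Q$ be a box of side $r$. Suppose that $u,v$ are real, $Gu=G^*v=0$ in $P$, and $\mu_u(\frac12P)\ge\mu_u(P)/400$. Then the partition of $P$ into boxes $P'$ of side $2^{-j}r$ satisfies
\[
\sum_{P'}\cH(P')\le(1-c)\,\cH(P).
\]
\end{lem}

\begin{proof}
Normalise so that $\mu_u(P)=\mu_v(P)=r^{1/2}$, and put $\Delta=\sum_{P'}|\mu_u(P')-\mu_v(P')|$. By Cauchy--Schwarz,
\[
2\cH(P)-2\sum\cH(P')=\sum\Big(\sqrt{\mu_u(P')}-\sqrt{\mu_v(P')}\Big)^2\ge\frac{\Delta^2}{4r^{1/2}} .
\]
So it suffices to show that $\Delta\ge cr^{1/2}$.

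Choose squares $\frac12P\subset U_1\subset U\subset U_2\subset P$, with corners in $(r/64)\Z^2$ and gaps at least $r/64$. Proposition \ref{prop:poin} bounds the oscillations of $u$ and $v$ on $U_2$ by $C$. Then \eqref{eq:decay} gives
\begin{equation}\label{eq:cont}
\osc_{3Q_k(z)}u+\osc_{3Q_k(z)}v\le C2^{-ck}\qquad(z\in U,\ 8\le k\le j),
\end{equation}
provided $R_0$ is large in terms of $j$.

The first bound of Proposition \ref{prop:har} shows that $\osc_{U_1}u\ge c$. Change the sign of $v$ if necessary, multiply both functions by a constant of order one, and add a constant. We may then assume that $w=u+v$ takes values below $-1$ and above $2$ in $U_1$. By \eqref{eq:cont} and \eqref{eq:besov}, the hypotheses of Lemma \ref{lem:flux} hold for a large absolute $n$, once $j$ and $R_0$ are large. From now on $\delta$ and $N$ are constants.

By Markov's inequality, we can choose an offset from that lemma with two more properties. The boxes $P'$ that meet the net carry $(\mu_u+\mu_v)$-mass at most $C2^{-j}r^{1/2}$, and
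\[
\nu\sum_{e\subset U\text{ meets the net}}(|\nabla_eu|+|\nabla_ev|)\le C(\nu r^{1/2})^{1/2}\le CR_0^{-1/4}r^{1/2}.
\]
Write $F=f(w)$. If $j$ is large, \eqref{eq:cont} shows that $f$ is constant on the range of $w$ over any box or edge that meets the level-curve part of $\Gamma$. So the edges that meet $\Gamma$ contribute $O(R_0^{-1/4}r^{1/2})$ to \eqref{eq:flux}, and to each of the sums below.

Let $\mathsf R(z,z')=F(z')-F(z)-f'(w(z))(w(z')-w(z))$. Then
\[
\sum_DAF=\sum_Df'(w)Aw+\frac12\sum_{z\in D}\sum_{z'\sim z}b(z,z')\mathsf R(z,z').
\]
The flow $b$ is antisymmetric, and $\mathsf R(z,z')-\mathsf R(z',z)=O(|w(z')-w(z)|^3)$. Hence the edges inside $D$ contribute $O(2^{-cj}r^{1/2})$ to the last sum.

In the first sum we have $Aw=-\nu S(u-v)$. Sum by parts, and use \eqref{eq:cont} together with $\nabla w\,\nabla(u-v)=(\nabla u)^2-(\nabla v)^2$. This gives
\[
\sum_DAF=\sum_{z\in D}f''(w(z))\big(\mu_u(\{z\})-\mu_v(\{z\})\big)+O\big((2^{-cj}+R_0^{-1/4})r^{1/2}\big).
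\]
On a box $P'$ that does not meet the net, $\mathbf 1_Df''(w)$ is constant up to $O(2^{-cj})$. So \eqref{eq:flux} implies
\[
\delta r^{1/2}\le C\Delta+C\big(2^{-cj}+R_0^{-1/4}\big)r^{1/2}.
\]
Choose $j$ large, and then $R_0$ large.
\end{proof}

\begin{prop}\label{prop:sing}
There is $\alpha>0$ such that the following holds with probability at least $1-CR^{-50}$, where $R=r/\nu^2$. Whenever $Gu=G^*v=0$ in $3Q$,
\[
\sum_{z\in Q}\cH(\{z\})\le CR^{-\alpha}\,\cH(3Q).
\]
\end{prop}

\begin{proof}
We may assume that $R$ is large and that $u,v$ are real. Work on the event of Lemma \ref{lem:tame} with $k=j$ and $n=\lfloor\frac12\log_2R\rfloor$. Call a box of side at least $2^{-n}r$ \emph{active} if it lies in $3Q'$ for a $j$-excellent $Q'$ of the same side. For a small $c_1>0$, every box $P\subset3Q$ of dyadic side at least $2^{-n}r$ satisfies
\begin{equation}\label{eq:lyap}
\sum_{P'}\cH(P')\exp\Big(c_1\mathbf 1\{P\text{ active},\,P'\subset\tfrac12P\}-\frac{c_1}{10}\Big)\le\cH(P).
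\end{equation}
This is immediate if $P$ is not active, or if the boxes $P'\subset\frac12P$ carry at most $\cH(P)/20$. In the remaining case $\mu_u(\frac12P)\ge\mu_u(P)/400$, and Lemma \ref{lem:step} applies.

Shift the dyadic partitions by a uniform vector in $\{0,\dots,r-1\}^2$, and choose a uniform residue class modulo $j$. Iterate \eqref{eq:lyap} over the partitions of side $2^{-k}r$, with $k<n$ in this class. We get
\[
\sum_{z\in Q}\cH(\{z\})\exp\Big(c_1\Sigma(z)-\frac{c_1}{10}\Big(\frac nj+1\Big)\Big)\le\cH(3Q),
\]
where $\Sigma(z)$ counts the steps at which $z\in\frac12P$ for an active $P$. For each $z$, the mean of $\Sigma(z)$ over the shift and the residue is at least $\frac14\cdot\frac{9n}{10j}$. By Jensen's inequality, the mean of the exponential is at least $c\,e^{c_1n/(8j)}$.
\end{proof}

\subsection*{Changing the viscosity}

Fix a smooth compactly supported probability density $\chi$ on $\R$, and put $B_i^\rho=B_i*\rho^{-1}\chi(\cdot/\rho)$. Given $B$, let $Z=Z^{\eps,\rho}$ solve
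\begin{equation}\label{eq:sde}
dZ=\big((B_1^\rho)'(Z_2),(B_2^\rho)'(Z_1)\big)\,dt+\sqrt\eps\,d\widetilde B,\qquad Z(0)=0,
\end{equation}
where $\widetilde B$ is an independent planar Brownian motion. The drift is smooth and grows sublinearly, so the equation is well posed.

\begin{prop}\label{prop:res}
Fix $l>0$ and $k\in\R^2$, and let $\tau$ be an independent exponential time of rate $l$. The limit
\[
\Phi_{l,k}(B):=\lim_{\eps\to0}\lim_{\rho\to0}\E\big[e^{\ii k\cdot Z^{\eps,\rho}(\tau)}\,\big|\,B\big]
\]
exists in $L^1$. Under any coupling as in Theorem \ref{thm:que},
\[
\mathbf E_0\exp(\ii T^{-2/3}k\cdot X_{T\tau})\to\Phi_{l,k}(B)\qquad\text{in }L^1 .
\]
\end{prop}

\begin{proof}
Put $L=T^{2/3}$ and $\lambda=l/T$. Constants may depend on $l$. Let $\vartheta_z$ be the shift of the environment. For $f\in L^2(\P)$ define
\[
\mathcal R_\nu f(\omega)=\mathbf E_0\big[e^{\ii k\cdot X_{T\tau}/L}f(\vartheta_{X_{T\tau}}\omega)\big],
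\]
where the walk has viscosity $\nu$. Identify $f$ with the field $z\mapsto e^{\ii k\cdot z/L}f(\vartheta_z\omega)$. Then $S$ and $A$ act on $L^2(\P)$ as a symmetric and an antisymmetric operator, and $\mathcal R_\nu=\lambda(\lambda-\nu S-A)^{-1}$.

Let $|f|\le1$, and let $u,v$ be the fields of $\mathcal R_\nu1$ and $\mathcal R_\nu^*f$. Their energy measures are stationary, and
\[
|u|,|v|\le1,\qquad|Gu|,|G^*v|\le2\lambda,\qquad\E\mu_u(\{0\}),\ \E\mu_v(\{0\})\le\lambda .
\]
Write $\nu=\eps T^{1/3}$ with $\eps\le1$, and take $Q$ of side $r\asymp\eps L$. Then $R\asymp1/\eps$ and $\lambda r^2\asymp\eps\nu$.

\emph{Step 1: a crude energy bound.} Number the corners of each face anticlockwise. For finitely supported $\phi$, summation by parts gives
\begin{equation}\label{eq:face}
\sum\phi\,Au=\frac12\sum_{\text{faces}}\Psi\cdot\big[(\phi_3-\phi_1)(u_4-u_2)-(\phi_4-\phi_2)(u_3-u_1)\big],
\end{equation}
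where $\Psi$ is evaluated at the centre of the face and may be shifted by a constant.

Treat the real and imaginary parts of $u$ separately. Test $Gu$ against $\phi=\varphi^2u$, where $\varphi$ is a cutoff between $2Q$ and $3Q$. The bracket in \eqref{eq:face} is at most $Cr^{-1}(|\nabla(\varphi u)|+r^{-1})$. The symmetric part contributes $-\mu_{\varphi u}(\Z^2)+O(\nu)$. Cauchy--Schwarz therefore gives
\[
\mu_u(Q)\le C\big(\nu+\lambda r^2+(\osc_{5Q}\Psi)^2/\nu\big).
\]
The same holds for $v$. Hence
\begin{equation}\label{eq:crude}
\|\mu_u(Q)\|_{L^2(\P)}+\|\mu_v(Q)\|_{L^2(\P)}\le C\eps^{-2}\lambda r^2 .
\end{equation}

\emph{Step 2: raising the viscosity.} Since $\partial_\nu\mathcal R_\nu=\lambda^{-1}\mathcal R_\nu S\mathcal R_\nu$, we have
\[
|\nu\,\partial_\nu\langle f,\mathcal R_\nu1\rangle|\le\lambda^{-1}\E\cH(\{0\})\le(\lambda r^2)^{-1}\,\E\sum_{z\in Q}\cH(\{z\}).
\]
Replace $u$ and $v$ in $5Q$ by the $G$-harmonic and $G^*$-harmonic functions with the same boundary values. By the energy identity and the usual Dirichlet Poincar\'e inequality, the differences have energy at most $Cr^4\lambda^2/\nu\le C\eps\lambda r^2$.

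Apply Proposition \ref{prop:sing} to the harmonic functions, and use \eqref{eq:crude} on its exceptional event. After decreasing $\alpha$ if necessary, this gives $|\nu\,\partial_\nu\langle f,\mathcal R_\nu1\rangle|\le C(\nu T^{-1/3})^\alpha$. Integrate against $d\nu/\nu$ and optimise over $f$:
\begin{equation}\label{eq:visc}
\|\mathcal R_11-\mathcal R_{\eps T^{1/3}}1\|_{L^1(\P)}\le C\eps^\alpha,\qquad T^{-1/3}\le\eps\le1 .
\end{equation}

\emph{Step 3: smoothing the drift.} Now fix $\eps$ and take $\nu=\eps T^{1/3}$. Convolve $\omega_1$ and $\omega_2$ with the probability weights proportional to $\chi(\cdot/(\rho L))$, and mark the resulting objects with a superscript $\rho$. The field $\Psi-\Psi^\rho$ is stationary, where $\Psi^\rho$ is the corresponding convolution of $\Psi$. Doob's inequality on intervals of length $\rho L$ gives, for large $T$,
\[
\big\|\max_Q|\Psi-\Psi^\rho|\big\|_{L^4(\P)}\le C\rho^{1/4}L^{1/2}.
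\]
The resolvent identity reads $\langle f,(\mathcal R_\nu-\mathcal R_\nu^\rho)1\rangle=\lambda^{-1}\langle(\mathcal R^\rho_\nu)^*f,(A-A^\rho)\mathcal R_\nu1\rangle$. Express the right side by the stationary form of \eqref{eq:face}, and average over the faces of $Q$. Use H\"older's inequality, with \eqref{eq:crude} for $u$ and the mean energy bound $\lambda$ for $(\mathcal R^\rho_\nu)^*f$. The result is
\begin{equation}\label{eq:smooth}
\|\mathcal R_\nu1-\mathcal R_\nu^\rho1\|_{L^1(\P)}\le C\nu^{-1}\rho^{1/4}L^{1/2}\eps^{-1}=C\eps^{-2}\rho^{1/4}.
\end{equation}

For fixed $\eps$ and $\rho$, the rescaled smoothed walk has jumps of size $1/L$ and infinitesimal covariance $\eps$ times the identity. Its drift converges locally uniformly to that of \eqref{eq:sde}. By the standard diffusion approximation theorem \cite[Chapter 7, Theorem 4.1]{EK}, its quenched law converges to that of $Z^{\eps,\rho}$. Thus $\mathcal R_\nu^\rho1\to\E[e^{\ii k\cdot Z^{\eps,\rho}(\tau)}\mid B]$ in $L^1$.

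By \eqref{eq:smooth}, these limits are Cauchy as $\rho\to0$, and $\mathcal R_{\eps T^{1/3}}1$ converges to their limit. By \eqref{eq:visc}, the new limits are Cauchy as $\eps\to0$, and $\mathcal R_11$ converges to $\Phi_{l,k}(B)$.
\end{proof}

\section{Proof of Theorems \ref{thm:ann} and \ref{thm:que}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{thm:que}]
The moment bound follows from \eqref{eq:upper} and Lemma \ref{lem:tame}.

\emph{Convergence.} By \eqref{eq:upper} and \eqref{eq:holder}, the kernels $q^T$ are tight for locally uniform convergence, and their limit points are continuous. Let $(B,q)$ be a limit point in law of $(B,q^T)$.

By \eqref{eq:tail} and \eqref{eq:upper}, applied on dyadic annuli, distant points $z$ make a uniformly negligible contribution to
\[
\int q^T_t(x,z)\,dz,\qquad\int q^T_t(z,y)\,dz,\qquad\int q^T_s(x,z)q^T_t(z,y)\,dz .
\]
So $q$ is a transition density that preserves Lebesgue measure.

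Apply Proposition \ref{prop:res} in the environment seen from $\lfloor T^{2/3}x\rfloor$. Almost surely, for all rational $x,k$ and $l>0$,
\[
\int_0^\infty\!\!\int_{\R^2}le^{-lt}e^{\ii k\cdot(y-x)}q_t(x,y)\,dy\,dt=\Phi_{l,k}(B^{(x)}),
\]
where $B^{(x)}$ is the pair $B$ recentred at $x$. These countably many numbers determine the continuous kernel $q$. Hence $q$ is a measurable function $q^B$ of $B$, the same for every limit point. Convergence in law of $(B,q^T)$ to $(B,q^B)$ implies convergence in probability, which proves (ii).

The convergence also shows that the law of $q=q^B$ is invariant under translations, and under the scalings $q_t(x,y)\mapsto a^2q_{a^{3/2}t}(ax,ay)$.

\emph{Positivity.} Put
\[
\mathsf t(x,y)=\inf\{t:q_t(x,y)>0\},\qquad\mathsf t^*=\sup_{x,y\in[0,1]^2}\mathsf t(x,y).
\]
By continuity and the Chapman--Kolmogorov equation, $\mathsf t$ satisfies the triangle inequality.

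Fix $n$, and let $L=T^{2/3}$ be a large power of two. By Lemma \ref{lem:tame}, with probability at least $1-C2^{-100n}$ one of the squares $[0,2^iL]^2$, $1\le i\le n$, is good. Lemma \ref{lem:green}(iv) then gives
\[
\int_0^\infty q_t^T(x,y)\,dt\ge c2^{-n/2}\qquad\text{for all }x,y\in[0,1]^2 .
\]
By \eqref{eq:upper}, the supremum over such $x,y$ of $\int_{8^n}^\infty q^T_t(x,y)\,dt$ has $L^a(\P)$ norm at most $C_a2^{-n}$, for every $a$. So with probability at least $1-C2^{-100n}$, the integral over $[0,8^n]$ alone is at least $c2^{-n/2}$ for all these $x,y$.

Times $t<\eta$ contribute at most $\eta$ after integration in either space variable. We can therefore pass to the limit. With the same probability, for all $x,y\in[0,1]^2$ both $\int_0^{8^n}q_t(x,z)\,dt$ and $\int_0^{8^n}q_t(z,y)\,dt$ are positive for almost every $z\in[0,1]^2$. Thus $\P(\mathsf t^*>2\cdot8^n)\le C2^{-100n}$, and $\mathsf t^*$ has a finite eighth moment.

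Cut $[0,1]^2$ into $j^2$ equal squares. Any two points are joined by a chain of at most $2j$ of them. By scaling and translation invariance,
\[
\E\,\mathsf t^*\le2j\cdot j^{2/8}\cdot j^{-3/2}\,\|\mathsf t^*\|_{L^8}\longrightarrow0\qquad(j\to\infty).
\]
So, almost surely, $\mathsf t$ vanishes identically on $\R^2\times\R^2$.

For each $x$, the set $\{t:q_t(x,x)>0\}$ is now open, closed under addition, and has arbitrarily small elements. It is therefore all of $(0,\infty)$. Given $t,x,y$, choose $s<t$ with $q_s(x,y)>0$. Since $q_{t-s}(x,x)>0$, we conclude that $q_t(x,y)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ann}]
Put $\varrho(y)=\E q^B_1(0,y)$ and $\varrho^T(y)=\E q_1^T(0,y)$. By Theorem \ref{thm:que}, including its moment bound, $\varrho^T\to\varrho$ pointwise, and $\varrho$ is a bounded, strictly positive probability density.

By \eqref{eq:holder} for the reversed walk, the functions $\varrho^T$ are asymptotically equicontinuous, uniformly on $\R^2$. So $\varrho$ is continuous and the convergence is locally uniform. By \eqref{eq:tail}, the mass of $\varrho^T$ outside a large ball is uniformly small. Together with equicontinuity, this makes $\varrho^T$ itself uniformly small there, so the convergence is uniform on $\R^2$. Finally, \eqref{eq:tail} makes every power of $t^{-2/3}|X_t|$ uniformly integrable, which gives the statement about moments.
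\end{proof}

\end{document}
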